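\documentclass{amsart}
\usepackage{amsmath,amssymb}
\usepackage{hyperref}

\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conjecture}[theorem]{Conjecture}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fD}{\mathfrak{D}}
\newcommand{\ba}{\boldsymbol{\alpha}}
\newcommand{\mes}{\operatorname{mes}}

\begin{document}

\title[Incidences and mean values for $(n,n^3)$]{A sharp incidence theorem and an extended mean value theorem for the curve $(n,n^3)$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
In this paper, we prove the incidence form of the discrete restriction conjecture for the curve $(n,n^3)$. For finite sets $U,P\subseteq\Z^2$, the number of pairs in $U\times P$ differing by $(n,n^3)$ with $1\le n\le N$ is
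\[
O\bigl(N^{\epsilon}|U|^{3/4}|P|^{1/2}+|U|+|P|\bigr).
\]
This replaces the Szemer\'edi--Trotter exponent $4/3$ by the optimal exponent $5/4$. We also obtain the conjectured mean square of the associated weighted Weyl sum over every open set of small doubling. Furthermore, the $2s$-th moment of the Weyl sum over an arbitrary set $A\subseteq[1,N]$ is $O(N^{\epsilon}|A|^{2s-4+2^{3-s}})$, the conjectured exponent being $2s-4$ for $s\ge4$. The main tool is a divisor bound for arbitrary sets of lattice points, proved with determinants of unbounded degree. The eighth moment conjecture itself is not proved here.
\end{abstract}

\maketitle

\section{Introduction}

In this paper, we establish several sharp estimates predicted by the following conjecture (see \cite{Bo,HW}). We write $\T=\mathbb{R}/\Z$ and $e(z)=e^{2\pi iz}$, and $\|\cdot\|_p$ denotes the $\ell^p$ norm.

\begin{conjecture}\label{conj}
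For every complex sequence $\fa=(a_n)_{1\le n\le N}$, one has
\begin{equation}\label{eq:L8}
\int_{\T^2}\Bigl|\sum_{1\le n\le N}a_ne(\alpha_1n+\alpha_2n^3)\Bigr|^8d\ba\ll N^{\epsilon}\|\fa\|_2^8 .
\end{equation}
Equivalently, for every open set $\fD\subseteq\T^2$, one has
\begin{equation}\label{eq:D}
\int_{\fD}\Bigl|\sum_{1\le n\le N}a_ne(\alpha_1n+\alpha_2n^3)\Bigr|^2d\ba\ll N^{\epsilon}\mes(\fD)^{3/4}\|\fa\|_2^2 .
\end{equation}
\end{conjecture}

H\"older's inequality leads from \eqref{eq:L8} to \eqref{eq:D}, and the converse follows on taking $\fD$ to be a superlevel set. The case $a_n=1$ of \eqref{eq:L8} is an endpoint of Wooley's extended main conjecture in Vinogradov's mean value theorem \cite[Conjecture 8.2]{Wo23}. Oh and Yeon \cite{OY} took an intermediate step towards this case, and pointed out that decoupling does not appear to reach it.

Bourgain \cite{Bo} proved the analogue of \eqref{eq:L8} for the sixth moment, which gives \eqref{eq:D} with $2/3$ in place of $3/4$. The conjectured bound $N^{p/2-4+\epsilon}\|\fa\|_2^p$ for the $p$-th moment was obtained for $p\ge14$ by Hu and Li \cite{HL}, for $p\ge12$ by Lai and Ding \cite{LD}, and for $p\ge10$ by Hughes and Wooley \cite{HW}. The sharp ninth moment is due to Wooley \cite{Wo15} when $a_n=1$, and to Maldague \cite{Ma} when $|a_n|\le1$. These supercritical estimates contain powers of $N$, and so lose their force when the support of $\fa$ is sparse.

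The work closest to ours is that of Lai and Wu \cite{LW}. When $\fa$ is the indicator function of a set $A$, they bound the integral in \eqref{eq:L8} by $N^{\epsilon}(N|A|^3+|A|^{9/2})$. They do so by counting edges in a graph whose edges are chords of the curve. We borrow this graph, together with their bound for common neighbours of two points on a vertical line (Lemma \ref{lem:vertical} below). A revised version of \cite{LW}, which also employs determinants, proves \eqref{eq:L8} with a loss of $N^{7/15}$. We have not compared that proof with ours, and we claim no priority for the case $s=4$ of Corollary \ref{cor:moments}.

\bigskip

To state our theorems, we introduce some notation. Fix $\varphi\in\Z[t]$ of degree $k\ge3$, and put
\[
\gamma(n)=(n,\varphi(n)),\qquad f(\ba;\fa)=\sum_{1\le n\le N}a_ne(\ba\cdot\gamma(n)).
\]
For finite sets $U,P\subseteq\Z^2$, define
\[
I(U,P)=\#\{(Y,Z)\in U\times P:\ Z-Y=\gamma(n)\text{ for some }1\le n\le N\}.
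\]
Thus $I(U,P)$ counts the incidences between $|P|$ points and $|U|$ translates of an arc of the curve.

\begin{theorem}\label{thm:inc}
For all finite sets $U,P\subseteq\Z^2$, one has
\[
I(U,P)\ll N^{\epsilon}|U|^{3/4}|P|^{1/2}+|U|+|P|.
\]
\end{theorem}

\begin{theorem}\label{thm:ext}
We have the following, for every sequence $\fa$.

(i) If $\Phi:\T^2\to\mathbb{C}$ has an absolutely convergent Fourier series, then
\[
\int_{\T^2}|f(\ba;\fa)\Phi(\ba)|^2d\ba\ll N^{\epsilon}\|\fa\|_2^2\,\|\widehat\Phi\|_{8/5}^2 .
\]

(ii) If $\fD\subseteq\T^2$ is open and $\mes(\fD+\fD)\le K\mes(\fD)$, then
\[
\int_{\fD}|f(\ba;\fa)|^2d\ba\ll KN^{\epsilon}\mes(\fD)^{3/4}\|\fa\|_2^2 .
\]
\end{theorem}

For comparison, the Szemer\'edi--Trotter theorem for curves \cite{PS} has main term $(|U||P|)^{2/3}$. That bound is attained by the parabola, so curvature alone cannot give Theorem \ref{thm:inc}. The new content of the theorem lies in the sparse range: when $|U|\ge N^2$ and $U$ occupies $O(N)$ vertical lines, the vertical line argument of \cite{LW} suffices.

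Let us show that Theorem \ref{thm:inc} is sharp for $\varphi(t)=t^3$, apart from the factor $N^\epsilon$. For integers $1\le q\le T\le N$, take
\[
U=q\Z^2\cap([0,T]\times[0,T^3]),\qquad P=U+\{\gamma(1),\dots,\gamma(T)\}.
\]
Then $|U|\asymp T^4/q^2$. Since $P$ meets only $q$ classes modulo $q$, one has $|P|\ll T^4/q$. Hence $I(U,P)\ge T|U|\gg|U|^{3/4}|P|^{1/2}$. These examples cover the range $|U|\le|P|\le|U|^{3/2}$, above which the term $|P|$ dominates. The range $|P|\le|U|$ is equivalent to the range $|U|\le|P|$, because $I(U,P)=I(-P,-U)$.

Theorem \ref{thm:ext}(i) is exactly the inequality that \eqref{eq:L8} would give by way of the H\"older and Hausdorff--Young inequalities. Part (ii) confirms \eqref{eq:D} whenever $K=N^{o(1)}$. This includes all convex sets and all Bohr sets of rank $o(\log N)$. The exponent $3/4$ is optimal for $\varphi(t)=t^3$, as one sees by taking $a_n=1$ and a small box of dimensions comparable to $N^{-1}\times N^{-3}$ at the origin.

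\begin{corollary}\label{cor:moments}
For $A\subseteq\{1,\dots,N\}$, let $J_s(A)$ be the number of solutions of
\[
\sum_{1\le i\le s}(n_i-n_{s+i})=\sum_{1\le i\le s}(\varphi(n_i)-\varphi(n_{s+i}))=0
\]
with $n_i\in A$. Then, for every integer $s\ge2$, one has
\[
J_s(A)\ll N^{\epsilon}|A|^{2s-4+2^{3-s}} .
\]
\end{corollary}

When $\varphi(t)=t^3$ and $s\ge4$, Conjecture \ref{conj} predicts the exponent $2s-4$, and the sets $A=\{1,\dots,T\}$ show that no smaller exponent is possible. Bourgain's theorem gives $2s-3$, which is the general exponent for points on convex curves \cite{CDW}. The tenth moment of Hughes and Wooley improves on this only when $|A|>N^{1/2}$.

We stress what is not achieved. We do not remove the factor $K$ from Theorem \ref{thm:ext}(ii), and so Conjecture \ref{conj} remains open. Our results give no new moment estimate when $a_n=1$ for all $n\le N$.

\bigskip

The three statements above follow from a single more general theorem. For finite $U\subseteq\Z^2$ and $Z\in\Z^2$, write
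\[
r_U(Z)=\#\{1\le n\le N:\ Z-\gamma(n)\in U\}.
\]

\begin{theorem}\label{thm:main}
For each $\epsilon>0$ there is a constant $C=C(\varphi,\epsilon)$ with the following property. For every finite $U\subseteq\Z^2$, there are functions $\rho_1,\rho_2:\Z^2\to[0,\infty)$ such that
\[
r_U\le C+\rho_1+\rho_2,\qquad \|\rho_1\|_1\le|U|,\qquad \|\rho_2\|_2^2\ll N^{\epsilon}|U|^{3/2}.
\]
\end{theorem}

This may be viewed as an arithmetic counterpart of the bound of Guth and Katz \cite{GK} for lines in three dimensions, with the primes supplying the third dimension.

Throughout, we fix an integer $X\ge100$ with $X\asymp N^k$ and $\gamma(n)\in[-X,X]^2$ for $1\le n\le N$. By a \emph{tile} we mean a square $X\mathbf{i}+[0,X)^2$ with $\mathbf{i}\in\Z^2$. For each $Z$, the points $Z-\gamma(n)$ with $1\le n\le N$ lie in at most nine tiles.

\begin{proof}[Proof of Theorems \ref{thm:inc} and \ref{thm:ext} and Corollary \ref{cor:moments}]
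Since $I(U,P)=\sum_{Z\in P}r_U(Z)$, Theorem \ref{thm:inc} follows from Theorem \ref{thm:main} and Cauchy's inequality.

Let $A\subseteq\{1,\dots,N\}$ and $r=1_U*1_{\gamma(A)}$. Then $r\le\min\{|A|,r_U\}$ and $\|r\|_1=|A||U|$. Hence
\[
\|r\|_2^2\le\sum_Zr(Z)(C+\rho_1(Z)+\rho_2(Z))\le(C+1)|A||U|+\|r\|_2\|\rho_2\|_2,
\]
and therefore
\begin{equation}\label{eq:conv}
\|1_U*1_{\gamma(A)}\|_2^2\ll|A||U|+N^{\epsilon}|U|^{3/2}.
\end{equation}
Using \eqref{eq:conv} when $|U|\le|A|^4$, and the trivial bound $|A|^2|U|$ otherwise, we find that
\begin{equation}\label{eq:conv2}
\|1_U*1_{\gamma(A)}\|_2\ll N^{\epsilon}|A|^{1/2}|U|^{5/8}.
\end{equation}

To pass from sets to weights, we write $|c|=\int_0^\infty1_{\{|c|>t\}}dt$. If $c$ is supported on at most $n$ points and $p\ge1$, then
\begin{equation}\label{eq:layer}
\int_0^\infty\#\{|c|>t\}^{1/p}dt\le\int_0^{\|c\|_p}\min\{n^{1/p},\|c\|_p/t\}\,dt\le(1+\log n)\|c\|_p .
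\end{equation}
Regard $\fa$ as a function on $\Z^2$ supported on the curve. Let $b=\widehat\Phi$, and let $b_Q$ be its restriction to the tile $Q$. By Minkowski's inequality, \eqref{eq:conv2} and \eqref{eq:layer}, one has $\|b_Q*\fa\|_2\ll N^{\epsilon}\|\fa\|_2\|b_Q\|_{8/5}$. Thus
\[
\|b*\fa\|_2^2\le9\sum_Q\|b_Q*\fa\|_2^2\ll N^{\epsilon}\|\fa\|_2^2\sum_Q\|b_Q\|_{8/5}^2\le N^{\epsilon}\|\fa\|_2^2\|b\|_{8/5}^2 .
\]
By Parseval's identity, this is Theorem \ref{thm:ext}(i).

For part (ii), we may suppose that $\mu=\mes(\fD)>0$. Take $\Phi=\mu^{-1}1_{\fD+\fD}*1_{-\fD}$. Then $0\le\Phi\le1$, and $\Phi=1$ on $\fD$. Moreover, $\|\widehat\Phi\|_2^2\le\int\Phi\le K\mu$, while $\|\widehat\Phi\|_1\le K^{1/2}$ by Cauchy's inequality and Parseval's identity. Hence
\[
\|\widehat\Phi\|_{8/5}^2\le\|\widehat\Phi\|_1^{1/2}\|\widehat\Phi\|_2^{3/2}\le K\mu^{3/4},
\]
and (ii) follows from (i).

Finally, let $r_s$ be the $s$-fold convolution of $1_{\gamma(A)}$, so that $J_s(A)=\|r_s\|_2^2$. By Minkowski's inequality, \eqref{eq:conv} and \eqref{eq:layer}, together with the bound $\|r_s\|_{4/3}^2\le\|r_s\|_1\|r_s\|_2$, we have
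\[
J_{s+1}(A)\ll N^{\epsilon}\bigl(|A|\|r_s\|_2^2+\|r_s\|_{4/3}^2\bigr)\le N^{\epsilon}\bigl(|A|J_s(A)+|A|^sJ_s(A)^{1/2}\bigr).
\]
Suppose that $J_s(A)\ll N^{\epsilon}|A|^{2s-4+\eta}$ with $0\le\eta\le2$. Since $\eta-1\le\eta/2$, it follows that $J_{s+1}(A)\ll N^{\epsilon}|A|^{2(s+1)-4+\eta/2}$. A non-zero vector has at most $k-1$ representations as $\gamma(x)-\gamma(y)$, so $J_2(A)\le k|A|^2$. We may therefore start from $s=2$ and $\eta=2$, and Corollary \ref{cor:moments} follows by induction.
\end{proof}

\section*{Structure of the paper and notation}

The rest of the paper proves Theorem \ref{thm:main}. In section \ref{sec2}, we establish the divisor bound for sets of lattice points (Theorem \ref{thm:sieve}) and record the facts that we need about chords. In section \ref{sec3}, we split $U$ into pieces lying on curves of bounded degree and a remainder. There we state Lemmas \ref{lem:poor} and \ref{lem:rich}, and deduce Theorem \ref{thm:main} from them. These two lemmas are proved in sections \ref{sec4} and \ref{sec5}. Apart from textbook facts, the only external input is the bound \eqref{eq:BCN}.

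Estimates involving $\epsilon$ are asserted for every $\epsilon>0$, and we write $\epsilon$ for a bounded multiple of $\epsilon$. Implicit constants may depend on $\epsilon$, $\varphi$, $s$ and the dimension $m$. Powers $X^\epsilon$ and $N^\epsilon$ are interchangeable. An \emph{irreducible curve} is the zero set of an irreducible polynomial in $\Q[u,v]$.

\section{Preliminary manoeuvre}\label{sec2}

Let $S\subseteq\Z^m$ be finite. Let $H_S(j)$ be the dimension of the space of functions on $S$ given by rational polynomials of degree at most $j$. We define the \emph{weight} of $S$ by
\[
w(S)=\sum_{j\ge0}(|S|-H_S(j)).
\]
The weight is invariant under invertible rational affine maps, and vanishes when $|S|\le1$.

Call a set of $|S|$ monomials a \emph{basis for $S$} if their restrictions to $S$ are linearly independent. A basis has at least $|S|-H_S(j)$ members of degree exceeding $j$. Equality holds for all $j$ if the basis is chosen greedily in order of degree. Hence $w(S)$ is the least possible sum of the degrees in a basis for $S$.

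Suppose that $|S|\ge2$. The term $j=0$ gives $w(S)\ge|S|/2$. When $m=2$, one has $H_S(j)\le(j+1)^2$, so each $j$ with $(j+1)^2\le|S|/2$ contributes at least $|S|/2$. Thus
\begin{equation}\label{eq:wlower}
w(S)\gg|S|^{3/2}\qquad(S\subseteq\Z^2,\ |S|\ge2).
\end{equation}

For $q\ge1$ and $c\in(\Z/q\Z)^m$, write
\[
S_{q,c}=\{Y\in S:\ Y\equiv c\ (\mathrm{mod}\ q)\},\qquad w_q(S)=\sum_cw(S_{q,c}).
\]
In the following theorem, $X$ may be any number with $X\ge100$.

\begin{theorem}\label{thm:sieve}
For every $S\subseteq[-X,X]^m\cap\Z^m$, one has
\[
\sum_{q\ge1}w_q(S)\ll X^{\epsilon}w(S).
\]
\end{theorem}

When $m=1$, one has $w(S)=\binom{|S|}{2}$, and this is the divisor bound applied to the differences of elements of $S$, in the spirit of Gallagher's larger sieve \cite{Ga}. The first step of the proof is the determinant method of Bombieri and Pila \cite{BP}, Heath-Brown \cite{HB} and Salberger \cite{Sa}, applied to all of $S$ at once. Related uses of many primes for ill-distributed sets appear in \cite{HV,Wa}. The second step passes from prime powers to all moduli.

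\begin{proof}
We first show that, for every $S\subseteq[-X,X]^m\cap\Z^m$,
\begin{equation}\label{eq:onestep}
\sum_{p\text{ prime}}\ \sum_{j\ge1}w_{p^j}(S)\le\Lambda w(S),\qquad\text{where }\Lambda=C_m\log X\log\log X
\end{equation}
and $C_m$ depends only on $m$. We may suppose that $n=|S|\ge2$. Choose a basis $M_1,\dots,M_n$ for $S$ whose degrees sum to $w(S)$, and put $\Delta=\det(M_i(Y))_{i\le n,\,Y\in S}$. This is a non-zero integer with $|\Delta|\le n!X^{w(S)}$. Since $n\le(3X)^m$ and $n\le2w(S)$, we have
\begin{equation}\label{eq:size}
\log|\Delta|\ll w(S)\log X.
\end{equation}

We claim that $q^{w_q(S)}$ divides $\Delta$ for every $q$. Apply the Laplace expansion along the blocks of columns given by the non-empty classes $T=S_{q,c}$. It then suffices to show that $q^{w(T)}$ divides $\det(G_i(Y))_{i\le|T|,\,Y\in T}$ for arbitrary integer polynomials $G_i$. Write $T=Y_0+qT'$ with $T'\subseteq\Z^m$, and expand
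\[
G_i(Y_0+qV)=\sum_{\mathbf{e}}g_{i,\mathbf{e}}\,q^{|\mathbf{e}|}V^{\mathbf{e}},\qquad g_{i,\mathbf{e}}\in\Z .
\]
By the Cauchy--Binet formula, the determinant equals
\[
\sum_{\mathcal{E}}\det(g_{i,\mathbf{e}})_{i\le |T|,\,\mathbf{e}\in\mathcal{E}}\cdot\det(V^{\mathbf{e}})_{\mathbf{e}\in\mathcal{E},\,V\in T'}\cdot\prod_{\mathbf{e}\in\mathcal{E}}q^{|\mathbf{e}|},
\]
where $\mathcal{E}$ runs over sets of $|T|$ exponent vectors. In a non-zero term, the monomials $V^{\mathbf{e}}$ form a basis for $T'$. Hence $\sum_{\mathbf{e}\in\mathcal{E}}|\mathbf{e}|\ge w(T')=w(T)$, which proves the claim.

It follows that $jw_{p^j}(S)\le\operatorname{ord}_p\Delta$. Moreover, $w_q(S)=0$ when $q>2X$, since each class then has at most one element. The left hand side of \eqref{eq:onestep} is therefore at most
\[
\sum_p\operatorname{ord}_p\Delta\sum_{j\le\log_2(2X)}\frac1j\ll\log|\Delta|\cdot\log\log X,
\]
and \eqref{eq:onestep} follows from \eqref{eq:size}.

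Now let $\Sigma_r$ be the sum of $w_q(S)$ over those $q$ with exactly $r$ distinct prime factors. Thus $\Sigma_0=w(S)$. Such a $q$ can be written in exactly $r$ ways as $q=q'p^j$ with $j\ge1$ and $p\nmid q'$. For each of these, the Chinese remainder theorem gives $w_q(S)=\sum_cw_{p^j}(S_{q',c})$. On applying \eqref{eq:onestep} to each set $S_{q',c}$, we obtain $r\Sigma_r\le\Lambda\Sigma_{r-1}$, whence
\[
\Sigma_r\le\frac{\Lambda^r}{r!}w(S).
\]
Only moduli $q\le2X$ contribute, so $\Sigma_r=0$ for $r>R$, where $R\ll\log X/\log\log X$. With $\theta=(\log\log X)^{-2}\le1$, we conclude by noting that
\[
\sum_{r\le R}\frac{\Lambda^r}{r!}\le\theta^{-R}\sum_{r\ge0}\frac{(\theta\Lambda)^r}{r!}=\exp(2R\log\log\log X+\theta\Lambda)\ll X^{\epsilon}.\qedhere
\]
\end{proof}

\bigskip

We next turn to the set of chords
\[
W=\{\gamma(x)-\gamma(y):\ 1\le x,y\le N,\ x\ne y\}.
\]
Since $x-y$ divides $\varphi(x)-\varphi(y)$, we see that
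\begin{equation}\label{eq:chord}
\text{every element of }W\text{ has the form }(h,hl)\text{ with }h,l\in\Z\text{ and }h\ne0.
\end{equation}
For $h\ne0$, the polynomial $\varphi(y+h)-\varphi(y)$ has degree $k-1$ in $y$. Hence each chord arises from at most $k-1$ pairs $(x,y)$. For finite $S,T\subseteq\Z^2$, define
\[
E(S,T)=\#\{(Y,Y')\in S\times T:\ Y-Y'\in W\}.
\]
Since $W=-W$, one has $E(S,T)=E(T,S)$. The following lemma is essentially contained in \cite{LW}. It is the only place where we need $k\ge3$ rather than $k\ge2$.

\begin{lemma}\label{lem:vertical}
If $T$ lies on a vertical line, then $E(S,T)\ll|S|+N^{\epsilon}|S|^{1/2}|T|$.
\end{lemma}

\begin{proof}
Fix $v\ne0$, and suppose that two chords differ by $(0,v)$. Write them as $\gamma(x+h)-\gamma(x)$ and $\gamma(x+g+h)-\gamma(x+g)$. Then $v\ll N^k$ and
\[
v=\varphi(x+g+h)-\varphi(x+g)-\varphi(x+h)+\varphi(x)=gh\Psi(x,g,h).
\]
Here $\Psi$ is an integer polynomial of degree $k-2\ge1$ in $x$, whose leading coefficient in $x$ is a non-zero constant. The divisor bound leaves $O(N^{\epsilon})$ choices for $g$ and $h$, and then there are at most $k-2$ choices for $x$.

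Let $d(Y)=E(\{Y\},T)$. By the above, for distinct $Y',Y''\in T$ there are $O(N^\epsilon)$ points $Y$ with $Y-Y'$ and $Y-Y''$ both in $W$. Hence
\[
\sum_{Y\in S}d(Y)(d(Y)-1)\ll N^{\epsilon}|T|^2 .
\]
Since $d\le1+\sqrt{d(d-1)}$ for integers $d\ge0$, the lemma follows from Cauchy's inequality.
\end{proof}

\section{Dissection along rich curves}\label{sec3}

A set with many points on a curve of low degree has weight much larger than the lower bound \eqref{eq:wlower}. We therefore treat such curves separately.

Let $U\subseteq[-X,X]^2\cap\Z^2$ be non-empty. Fix $\epsilon>0$, and put
\[
D=\lceil4/\epsilon\rceil,\qquad M=\max\{|U|^{1/2},D^2\}.
\]
If an irreducible curve $\mathcal{C}_1$ of degree at most $D$ contains more than $M$ points of $U$, we remove $U_1=U\cap\mathcal{C}_1$. We repeat this with the remaining points for as long as possible. The outcome is a list of distinct irreducible curves $\mathcal{C}_1,\dots,\mathcal{C}_J$ of degree at most $D$, and a partition
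\[
U=U_0\cup U_1\cup\dots\cup U_J
\]
with the following properties.

(a) For $1\le j\le J$, one has $U_j\subseteq\mathcal{C}_j$ and $|U_j|>M$. In particular, $J\le|U|^{1/2}$.

(b) For $1\le j\le J$, the set $V_j=U_0\cup U_{j+1}\cup\dots\cup U_J$ is disjoint from $\mathcal{C}_j$.

(c) Every irreducible curve of degree at most $D$ contains at most $M$ points of $U_0$.

\medskip

The next two lemmas are proved in sections \ref{sec4} and \ref{sec5}.

\begin{lemma}\label{lem:poor}
One has $E(U_0,U_0)\ll N^{\epsilon}|U|^{3/2}$.
\end{lemma}

\begin{lemma}\label{lem:rich}
One has $\sum_{1\le j\le J}E(V_j,U_j)\ll N^{\epsilon}|U|^{3/2}$.
\end{lemma}

No such bound holds for $E(U_j,U_j)$, since $\mathcal{C}_j$ may be a translate of our curve. The following proof avoids these pairs altogether.

\begin{proof}[Proof of Theorem \ref{thm:main}]
Suppose first that $U\subseteq[-X,X]^2$. Call an ordered pair of distinct points of $U$ \emph{separated} if there is no $j\ge1$ for which both points lie in $U_j$. By Lemmas \ref{lem:poor} and \ref{lem:rich}, the number of separated pairs with difference in $W$ is
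\begin{equation}\label{eq:sep}
E(U_0,U_0)+2\sum_{1\le j\le J}E(V_j,U_j)\ll N^{\epsilon}|U|^{3/2}.
\end{equation}

For $Z=(z_1,z_2)\in\Z^2$, put $B(Z)=U\cap\{Z-\gamma(n):1\le n\le N\}$, so that $r_U(Z)=|B(Z)|$. This set lies on the irreducible curve
\[
\Gamma_Z:\quad v=z_2-\varphi(z_1-u)
\]
of degree $k$. Since $k\ge2$, distinct points $Z$ give distinct curves $\Gamma_Z$. If $\Gamma_Z=\mathcal{C}_j$ for some $j$, necessarily unique, we put $\rho_1(Z)=|B(Z)\cap U_j|$ and $B'(Z)=B(Z)\setminus U_j$. Otherwise, we put $\rho_1(Z)=0$ and $B'(Z)=B(Z)$. Each $j$ is used by at most one $Z$, and so $\|\rho_1\|_1\le|U|$.

By B\'ezout's theorem, $|B'(Z)\cap U_j|\le kD$ for every $j\ge1$. Hence the number $\pi(Z)$ of separated pairs in $B'(Z)$ satisfies
\[
\pi(Z)\ge|B'(Z)|(|B'(Z)|-kD).
\]
On putting $\rho_2=\pi^{1/2}$, we find that $|B'(Z)|\le kD+\rho_2(Z)$, and thus
\[
r_U\le kD+\rho_1+\rho_2 .
\]
Two distinct points of $B(Z)$ differ by a chord, and a given pair lies in $B(Z)$ for at most $k-1$ values of $Z$. Therefore \eqref{eq:sep} gives $\|\rho_2\|_2^2\ll N^{\epsilon}|U|^{3/2}$. Note also that $\rho_1$ and $\rho_2$ vanish wherever $r_U$ does.

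For general $U$, we apply this conclusion, after a translation, to the intersection $U_Q$ of $U$ with each tile $Q$, and add the resulting functions. For each $Z$, at most nine of the numbers $r_{U_Q}(Z)$ are non-zero. Since $\sum_Q|U_Q|^{3/2}\le|U|^{3/2}$, the theorem follows with $C=9kD$.
\end{proof}

\section{Estimates off the rich curves}\label{sec4}

In this section, we prove Lemma \ref{lem:poor}. We bound the number of chords in any set by its weight, and then show that the weight of $U_0$ is small.

\begin{lemma}\label{lem:Ew}
For every $S\subseteq[-X,X]^2\cap\Z^2$, one has $E(S,S)\ll N^{\epsilon}w(S)$.
\end{lemma}

\begin{proof}
Let $q\ge1$, and consider the pairs counted by $E(S,S)$ whose first coordinates differ by $\pm q$. By \eqref{eq:chord}, both points of such a pair lie in the same class $T=S_{q,c}$, and then $|T|\ge2$. Let $T_u$ be the set of points of $T$ with first coordinate $u$. By Lemma \ref{lem:vertical} and \eqref{eq:wlower}, the number of these pairs within $T$ is
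\[
2\sum_uE(T_u,T_{u+q})\ll N^{\epsilon}\sum_u\bigl(|T_u|^{3/2}+|T_{u+q}|^{3/2}\bigr)\ll N^{\epsilon}|T|^{3/2}\ll N^{\epsilon}w(T).
\]
Summing over $c$ and $q$ gives $E(S,S)\ll N^{\epsilon}\sum_qw_q(S)$, and Theorem \ref{thm:sieve} completes the proof.
\end{proof}

The next lemma is classical.

\begin{lemma}\label{lem:CI}
Let $F,G\in\Q[u,v]$ be coprime polynomials of degrees $t,j\ge1$, and let $T\subseteq\Z^2$ be a set of common zeros of $F$ and $G$. Then $H_T(n)=|T|$ for all $n\ge t+j-2$.
\end{lemma}

\begin{proof}
The homogenisations of $F$ and $G$ are coprime, and so form a regular sequence in $\Q[u,v,z]$. The quotient $R$ is a graded Cohen--Macaulay ring of dimension one, with Hilbert series $(1-x^t)(1-x^j)(1-x)^{-3}$. Hence $\dim R_n=tj$ for $n\ge t+j-2$, and some linear form $L$ is not a zero divisor in $R$. For such $n$ it follows that $R_{n+1}=LR_n$. On evaluating at the points $(Y,1)$ with $Y\in T$, we obtain $H_T(n+1)\le H_T(n)$. Since $H_T(n)=|T|$ for large $n$, the lemma follows.
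\end{proof}

We also require a theorem of Binyamini, Cluckers and Novikov \cite{BCN}. There are absolute constants $c$ and $\kappa$ such that, for $X\ge3$, an irreducible projective plane curve over $\Q$ of degree $t$ has at most
\begin{equation}\label{eq:BCN}
c\,t^2X^{2/t}(\log X)^{\kappa}
\end{equation}
rational points of height at most $X$. If the curve is not absolutely irreducible, this already follows from B\'ezout's theorem. The quadratic dependence on $t$ is essential for us. The geometric part of the next proof is a crude form of a theorem of Ellia and Peskine \cite{EP}.

\begin{lemma}\label{lem:weight}
One has $w(U_0)\ll X^{\epsilon}M|U_0|$.
\end{lemma}

\begin{proof}
Consider an irreducible curve of degree $t\le2M$. If $t\le D$, it contains at most $M$ points of $U_0$, by (c). If $t>D$, then $2/t<\epsilon/2$, and by \eqref{eq:BCN} it contains $O(tMX^{\epsilon})$ points of $U_0$. Hence there is an integer $L$, with $M\le L\ll MX^{\epsilon}$, such that
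\begin{equation}\label{eq:tL}
\text{every irreducible curve of degree }t\le2M\text{ contains at most }tL\text{ points of }U_0 .
\end{equation}
We shall show that $H_{U_0}(5L)=|U_0|$. This gives $w(U_0)\le5L|U_0|$, as required.

Suppose otherwise. Then there is a non-zero function $b:U_0\to\Q$ such that $\sum_Yb(Y)G(Y)=0$ for all polynomials $G$ of degree at most $5L$. Let $F$ be a non-zero polynomial of least degree $d$ vanishing on the support of $b$. Counting coefficients shows that $1\le d\le2|U_0|^{1/2}\le2M$. Write $F=F_1F_2$, where $F_1$ is irreducible of degree $t\ge1$. By the minimality of $d$, the support $T$ of $bF_2$ is non-empty. It lies on the curve $F_1=0$, so $|T|\le tL$ by \eqref{eq:tL}. The function $bF_2$ annihilates all polynomials of degree at most $5L-d+t$, and therefore
\begin{equation}\label{eq:dep}
H_T(5L-d+t)<|T|.
\end{equation}

On the other hand, the polynomials of degree at most $L+t$, taken modulo $F_1$, form a space of dimension
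\[
\binom{L+t+2}{2}-\binom{L+2}{2}=tL+\frac{t(t+3)}{2}>|T|.
\]
Hence some polynomial of degree at most $L+t$ vanishes on $T$ and is not divisible by $F_1$. It is non-constant and coprime to $F_1$. By Lemma \ref{lem:CI}, we have $H_T(n)=|T|$ for all $n\ge L+2t-2$. Since $d+t\le4M\le4L$, one has $5L-d+t\ge L+2t$. This contradicts \eqref{eq:dep}.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:poor}]
Since $M\ll|U|^{1/2}$, Lemmas \ref{lem:Ew} and \ref{lem:weight} give
\[
E(U_0,U_0)\ll N^{\epsilon}w(U_0)\ll N^{\epsilon}|U|^{3/2}.\qedhere
\]
\end{proof}

\section{Estimates for the rich curves}\label{sec5}

In this section, we prove Lemma \ref{lem:rich}. We claim that, for $1\le j\le J$,
\begin{equation}\label{eq:claim}
E(V_j,U_j)\ll N^{\epsilon}\bigl(|U|+|U|^{1/2}|U_j|\bigr).
\end{equation}
Since $J\le|U|^{1/2}$ and $\sum_j|U_j|\le|U|$, the lemma follows from \eqref{eq:claim} by summation.

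If $\mathcal{C}_j$ is a vertical line, then \eqref{eq:claim} is immediate from Lemma \ref{lem:vertical}. Suppose, then, that $\mathcal{C}_j$ is not a vertical line, and let $t\le D$ be its degree.

We first find an equation for $\mathcal{C}_j$ of controlled height. By (a), we may choose $D^2+1$ points of $U_j$. By B\'ezout's theorem, the polynomials of degree at most $t$ vanishing at these points form a one-dimensional space, spanned by an equation of $\mathcal{C}_j$. This space is the kernel of a matrix of bounded size, whose entries are integers of modulus at most $X^D$. By Cramer's rule, the curve $\mathcal{C}_j$ has an equation $F\in\Z[u,v]$ of degree $t$ whose coefficients are $O(X^{O(1)})$, where the constants depend only on $D$.

Now fix $Y\in V_j$. By (b), the integer $F(Y)$ is non-zero, and it is $O(X^{O(1)})$. Suppose that $Y'\in U_j$ and $Y-Y'\in W$. By \eqref{eq:chord}, we may write $Y-Y'=(h,hl)$. Then $Y\equiv Y'\pmod h$, and hence
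\[
F(Y)\equiv F(Y')=0\pmod h.
\]
The divisor bound leaves $O(N^{\epsilon})$ possibilities for $h$. Each of them determines the vertical line containing $Y'$. As $\mathcal{C}_j$ is irreducible and is not a vertical line, it meets that line in at most $D$ points. Therefore $E(\{Y\},U_j)\ll N^{\epsilon}$, and summing over $Y\in V_j$ gives \eqref{eq:claim}. This completes the proof of Lemma \ref{lem:rich}, and with it the proof of Theorem \ref{thm:main}. \qed

\end{document}
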